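% Claude. Autonomous unpublished manuscript
\magnification=\magstep1
\def\C{{\bf C}}
\def\F{{\bf F}}
\def\Q{{\bf Q}}
\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\Qbar{\overline{\bf Q}}
\def\Hom{{\rm Hom}}
\def\cyc{{\rm cyc}}
\def\d{\partial}

\proclaim Products of three modular units. December 2026.

The conjectures of Bass--Tate and of Beilinson predict that the product of
any three units on a curve over a number field is a torsion element of
$K_3$. We prove this for the Siegel units of all levels, and hence for all
units on the modular curves $Y_0(N)$ and $Y_1(N)$ over $\Q$. It follows that
Beilinson's elements in $K_2$ of modular curves and elliptic curves have zero
product with every nonzero rational number. The proof arranges the triple
products into a modular symbol for $GL_3$ and compares the actions on it of
the Hecke operators of $GL_3$ and $GL_2$.

\proclaim Contents.

1. Introduction.

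Notation and terminology.

2. Siegel units.

3. Hecke operators on motivic cohomology.

4. Modular symbols.

5. Hecke eigenvalues of modular symbols.

6. The modular symbol $\Phi$.

7. Reduction to boundary terms.

8. The vanishing theorem.

9. Consequences and examples.

10. Open problems.

\proclaim 1.~Introduction.

In this paper we show that the cup product $g_ag_bg_c$ of any three Siegel
units vanishes in the motivic cohomology group $H^3(Y(N),\Q(3))$ of the
modular curve $Y(N)$ (theorem 8.2). There is no restriction on the level $N$
or on the torsion points $a$, $b$, $c$.

The background is as follows. Garland [Ga] proved that $K_2$ of a number
field is a torsion group. Bass and Tate [B-T] asked whether, more generally,
the Milnor group $K_n^M(F)$ is torsion when $F$ has transcendence degree at
most $n-2$ over $\Q$. The first case after Garland's is $K_3^M$ of the
function field of a curve over a number field. For curves of genus 0 it
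follows from Garland's theorem and Milnor's exact sequence, but we know of no
published proof for any curve of positive genus. Beilinson's conjectures on
mixed motives [Be87] predict a little more, namely that $H^3(Y,\Q(3))=0$ for
every smooth affine curve $Y$ over a number field. The reason is that this
group should be a quotient of an ${\rm Ext}^2$ between motives, and all such
groups should vanish over number fields.

For modular curves there is a standard supply of elements on which to test
these predictions. The products of two Siegel units are the elements of $K_2$
that Beilinson [Be85] related to values of $L$-functions and from which Kato
[Ka] built his Euler system. The products of three or more have been arranged
into modular symbols for $GL_n$ by Busuioc, Park, Patashnick and Stevens
[B-P-P-S]. We settle the conjectures above for all these longer products. We
do not prove that the whole of $H^3(Y(N),\Q(3))$ vanishes, as it is not known
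to be spanned by them.

The closest earlier result is the Manin relation
$$g_ag_b=g_{a+b}g_b+g_ag_{a+b}$$
in $K_2$, due to Brunault [Br08], [Br20] and Goncharov [Go]. This gives the
vanishing of $g_ag_bg_c$ in special cases such as $c=a+b$. We know of no
earlier vanishing theorem for general $a$, $b$, $c$.

Here is an outline of the proof, ignoring some correction terms which appear
because there is no Siegel unit $g_0$. Regard $a$, $b$, $c$ as the rows of a
$3\times2$ matrix, so that $GL_3$ acts on the left and $GL_2$ on the right.
\item{1.} The Manin relation says that the triple products are the values of
a modular symbol $\Phi$ for a congruence subgroup of $SL_3(\Z)$.
\item{2.} For a prime $p\equiv1\bmod N$, the Hecke operators $T_1$ and $T_2$
of $GL_3$ act on $\Phi$ as $1+pT$ and $p^2+T$, where $T$ is the Hecke operator
of the modular curve. This is a case of the Howe correspondence [H] for the
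pair $GL_3$, $GL_2$, and comes from counting subspaces mod $p$.
\item{3.} Although we cannot calculate $H^3(Y(N),\Q(3))$, Garland's theorem
implies that Hecke operators act on it through the Jacobian. So the
eigenvalues of $T$ have absolute value at most $2\sqrt p$, and those of $T_1$
and $T_2$ on $\Phi$ have different sizes. This cannot happen in the interior
cohomology of a congruence subgroup of $SL_3(\Z)$, where $T_1$ and $T_2$ are
adjoint. It forces $\Phi$ to come from cusp forms on just one of the two kinds
of maximal boundary faces.
\item{4.} The contribution of such a face is unchanged if we add multiples of
$c$ to $a$ and $b$. This makes it an eigenvector, with eigenvalue $d^2$, of a
Hecke correspondence of degree $d>1$ at a prime dividing the order of $c$.
This eigenvalue is too large for the Jacobian, so the contribution is zero.

Step 1 is essentially the construction of [B-P-P-S]; there are related
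cocycles for $GL_n$ in [B-C-G]. The idea that a modular symbol made of
Steinberg symbols should satisfy Eisenstein relations as in step 2 comes from
the work of Busuioc [Bu], Sharifi [S], and Sharifi and Venkatesh [S-V] on
cyclotomic units. The boundary cohomology used in step 3 was worked out by
Lee and Schwermer [L-Sc], and we give a direct proof of the part we need.

Sections 2 and 3 contain what we need about modular curves, and sections 4
and 5 what we need about $SL_3$. In section 6 we construct $\Phi$ and
find the correction terms. Steps 2 and 3 are carried out in section 7 and
step 4 in section 8. In section 9 we apply the theorem to modular curves over
$\Q$, to Beilinson's elements, and to torsion points of elliptic curves over
arbitrary fields of characteristic 0. Section 10 mentions some cases that the
method does not reach.

\proclaim Notation and terminology.

\item{$\sum_\cyc$} A sum over the three cyclic permutations of three objects.
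\item{$\xi|k$} The pullback of $\xi$ under $\tau\mapsto k\tau$, for
$k\in GL_2^+(\Q)$.
\item{$A^n$, $A$} The motivic cohomology of the tower of modular curves; see
section 2. $A=A^3$.
\item{$a,b,c$} Elements of $(\Q/\Z)^2$, written as rows.
\item{$\Gamma_n(N)$} The kernel of $SL_n(\Z)\rightarrow SL_n(\Z/N\Z)$. We
always take $N\ge3$.
\item{$\d$} The map from families to modular symbols; see section 4.
\item{$e_1,e_2,e_3$} The standard basis of the space $\Q^3$ of rows, or the
lines spanned by it.
\item{$f$} A test function.
\item{$g_a$} A Siegel unit.
\item{$h$, $k$} Elements of $GL_3(\Q)$ and $GL_2^+(\Q)$.
\item{$H^i(Y,\Q(n))$} Motivic cohomology, as in [Bl]. For a field $F$ we have
$H^n(F,\Q(n))=K_n^M(F)\otimes\Q$.
\item{$\lambda,\mu$} Lines, meaning 1-dimensional rational subspaces.
\item{$P$} A plane, meaning a 2-dimensional subspace of $\Q^3$.
\item{$\Qbar$} The algebraic numbers in $\C$.
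\item{$T$, $T_1$, $T_2$} Hecke operators; see sections 3 and 5.
\item{$X(N)$, $Y(N)$} The connected projective and affine modular curves of
$\Gamma_2(N)$ over $\Qbar$.
\item{$\Z^{3\times2}$} The integer matrices with 3 rows and 2 columns.

\proclaim Terminology.

\item{}{\bf Constant.} An element of $A^1$ coming from $\Qbar^*$.
\item{}{\bf Flag.} A pair $(\lambda,P)$ with $\lambda\subset P\subset\Q^3$.
\item{}{\bf Smooth.} A modular symbol or a family is smooth if it is invariant
under some congruence subgroup.
\item{}{\bf Test function.} A finite complex linear combination of
characteristic functions of cosets of lattices of full rank in a rational
vector space. We identify a set $U$ with its characteristic function, and
extend the operations $U\mapsto hU$ and $U\mapsto Uk$ linearly to get $hf$ and
$fk$.

\proclaim 2.~Siegel units.

In this section we collect the known relations between Siegel units.

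We put
$$A^n=\lim_{\longrightarrow\atop N}H^n(Y(N),\Q(n))\otimes\C,\qquad A=A^3.$$
The sum of the $A^n$ is a graded commutative ring, and $GL_2^+(\Q)$ acts on it
on the right by $\xi\mapsto\xi|k$, with scalars acting trivially. The
existence of transfer maps shows that $H^n(Y(N),\Q(n))\otimes\C$ is the
subspace of $A^n$ fixed by $\Gamma_2(N)$. The space $A^1$ is the group of
modular units tensored with $\C$, and we write it additively. Garland's
theorem [Ga] implies that $H^n(\Qbar,\Q(n))=0$ for $n\ge2$. In particular
{\it the product of two constants is zero}.

For $a=(\alpha,\beta)\ne0$ in $(\Q/\Z)^2$, with $0\le\alpha<1$, we let
$g_a\in A^1$ be the class of the Siegel unit
$$q^{(\alpha^2-\alpha+1/6)/2}\prod_{n\ge0}(1-q^{n+\alpha}e^{2\pi i\beta})
\prod_{n\ge1}(1-q^{n-\alpha}e^{-2\pi i\beta}),\qquad q=e^{2\pi i\tau}.$$
We have $g_a|k=g_{ak}$ for $k\in SL_2(\Z)$, and so $g_{-a}=g_a$. For $a\ne0$
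and a positive integer $m$ the infinite product gives
$$\sum_{mb=a}g_b=g_a,\qquad
g_{(\alpha,\beta)}\Big|\pmatrix{m&0\cr0&1\cr}
=\sum_{m\beta'=\beta}g_{(\alpha,\beta')},$$
and it also shows that the sum of the $g_b$ with $mb=0$, $b\ne0$ is the class
of the constant function $m$. See [K-L, chapter 2] or [Ka, sections 1 and 2].
In particular the span of the Siegel units contains $\Q^*$.

\proclaim Lemma 2.1. There is a linear map $g$ from test functions on $\Q^2$
to $A^1$ with $g(\Z^2)=0$ and $g(r(a+\Z^2))=g_a$ for $a\ne0$, $r\in\Q^*$. For
$k\in GL_2^+(\Q)$ it satisfies
$$g(fk)=g(f)|k+f(0)u_k,\qquad\hbox{where }u_k=g(\Z^2k).$$
If $k$ is a scalar $r\in\Q^*$ then $u_r$ is a constant, and $u_{-1}=0$.

Proof. The test functions vanishing at 0 are spanned by the sets $r(a+\Z^2)$
with $a\ne0$. The relations between these sets come from changing the signs of
$r$ and $a$ and from splitting a coset of $r\Z^2$ into cosets of $mr\Z^2$. The
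formulas above show that $g$ respects these relations, so $g$ is well defined.

For $f(0)=0$ the same formulas give $g(fk)=g(f)|k$ when $k$ is a scalar, an
element of $SL_2(\Z)$, or diagonal with entries $m$, 1. These matrices
generate $GL_2^+(\Q)$. The formula for general $f$ follows by applying this to
the difference of $f$ and $f(0)$ times the characteristic function of $\Z^2$.

Finally $u_{rs}=u_r+u_s$ and $u_{-1}=0$, and $-u_m$ is the sum of the $g_b$
with $mb=0$, $b\ne0$, which is a constant. Lemma 2.1 follows.

\proclaim Lemma 2.2. (Brunault, Goncharov.) Let $g_0$ be any element of $A^1$.
Then for all $a$ and $b$ we have $g_ag_b=g_{a+b}g_b+g_ag_{a+b}$ in $A^2$.

Proof. We include a version of the argument in [Go]. If one of $a$, $b$, $a+b$
is zero the identity follows from graded commutativity, whatever $g_0$ is, so
we may take $g_0=0$. Let $\Omega$ be an algebraic closure of the field of
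modular functions. The localization sequence shows that $A^2$ injects into
$K_2(\Omega)\otimes\C$, so we can work in this group.

Let $E$ be the elliptic curve $\C/(\Z\tau+\Z)$ with the differential
$2\pi\eta(\tau)^2dz$, regarded as a curve over $\Omega$. At each point we use a
local parameter whose differential there agrees with this one. Choose $N$ with
$Na=Nb=0$, and let $\theta$ be $N$ divided by the $N$th division polynomial of
$E$. Up to a root of unity $\theta(z)=N\vartheta(z)^{N^2}/\vartheta(Nz)$, where
$\vartheta$ is the Siegel function, whose values at nonzero torsion points are
the Siegel units. So $\theta$ has order $N^2-1$ at 0, order $-1$ at the other
$N$-torsion points, and no other zeros or poles. Its leading coefficient at any
$N$-torsion point $x$ has class $N^2g_x$.

Suslin's reciprocity law [Su] says that the tame symbols of an element of
$K_3^M(\Omega(E))$ have sum zero in $K_2(\Omega)$. We apply it to the symbol of
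the three functions $\theta(z-x_i)$, for $N$-torsion points $x_1$, $x_2$,
$x_3$, and divide by $N^4$. The result is
$$\sum_\cyc\Big(N^2g_{x_1-x_2}g_{x_1-x_3}
-\sum_{Nx=0}g_{x-x_2}g_{x-x_3}\Big)=0.$$
The inner sum changes sign under $x\mapsto x_2+x_3-x$, so it vanishes. Taking
$(x_1,x_2,x_3)=(0,a,a+b)$ gives lemma 2.2.

\proclaim 3.~Hecke operators on motivic cohomology.

In this section we bound the eigenvalues of Hecke operators on $A$.

By a Hecke operator of level $N$ we mean a finite integral combination
$Z=\sum_in_i\Gamma_2(N)k_i$ of cosets in $GL_2^+(\Q)$ which is invariant under
right multiplication by $\Gamma_2(N)$. Such operators form a ring. They act by
$\xi|Z=\sum_in_i\xi|k_i$ on $A^{\Gamma_2(N)}$, and by the same formula on the
holomorphic differentials of $X(N)$.

\proclaim Lemma 3.1. If a Hecke operator $Z$ of level $N$ kills the holomorphic
differentials of $X(N)$, then it kills $A^{\Gamma_2(N)}$.

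Proof. Put $X=X(N)$ and let $\pi$ be the map from $X$ to a point. The residues
at the cusps of an element of $H^3(Y(N),\Q(3))$ lie in $H^2(\Qbar,\Q(2))=0$, so
this element extends to some $\xi\in H^3(X,\Q(3))$. By subtracting a class
pushed forward from one cusp we can arrange that $\pi_*\xi\in H^1(\Qbar,\Q(2))$
is zero.

Choose $X'=X(N')$ so that each $k_i$ defines a morphism
$k_i:X'\rightarrow X$, and let $\pi'$ be the map from $X'$ to a point. The
morphism $y\mapsto\sum_in_i(k_i(y)-\infty)$ from $X'$ to the Jacobian of $X$
pulls back every invariant differential to zero, so it is constant. Let $D$ be
the sum of the graphs of the $k_i$ with multiplicities $n_i$. By the seesaw
principle the class of $D$ in ${\rm Pic}(X'\times X)$ is
$p_1^*\alpha+p_2^*\beta$ for some divisor classes $\alpha$, $\beta$, where $p_1$
and $p_2$ are the projections. Hence
$$\sum_in_ik_i^*\xi=p_{1*}(D\cdot p_2^*\xi)
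=\alpha\cdot\pi'^*\pi_*\xi+\pi'^*\pi_*(\beta\cdot\xi).$$
The first term is zero by the choice of $\xi$, and the second is zero because
$\pi_*(\beta\cdot\xi)$ lies in $H^3(\Qbar,\Q(3))=0$. Restricting to $Y(N')$
gives lemma 3.1.

For a prime $p\equiv1\bmod N$ we let $T$ be the Hecke operator given by the
integer matrices of determinant $p$ that are congruent to 1 mod $N$. These form
$p+1$ cosets $\Gamma_2(N)k_i$, and the lattices $\Z^2k_i$ are the $p+1$
sublattices of index $p$ in $\Z^2$.

\proclaim Corollary 3.2. The eigenvalues of $T$ on $A^{\Gamma_2(N)}$ have
absolute value at most $2\sqrt p$. If a Hecke operator $Z$ of level $N$ is a
sum of $d$ cosets, then its eigenvalues on $A^{\Gamma_2(N)}$ have absolute
value at most $d$.

Proof. Both bounds hold on holomorphic differentials. The first is the bound of
Eichler, Shimura and Weil for cusp forms of weight 2. The second holds because
each $k_i$ preserves the Petersson norm, when this is normalized to be
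independent of the level.

Let $Z$ be either of the two operators, and let $R$ be its characteristic
polynomial on $H^1(X(N)(\C),\Z)$. The roots of $R$ are the eigenvalues on
holomorphic differentials and their complex conjugates. The operator $R(Z)$
kills these differentials, so by lemma 3.1 it kills $A^{\Gamma_2(N)}$.
Corollary 3.2 follows.

\proclaim 4.~Modular symbols.

In this section we recall modular symbols in dimensions 2 and 3, and describe
the ones in dimension 3 that come from the boundary.

Let $W$ be a rational vector space of dimension $n=2$ or 3 and let $B$ be a
complex vector space. A modular symbol on $W$ with values in $B$ is an
alternating function $\phi[\lambda_1,\ldots,\lambda_n]$ of $n$ lines of $W$ which
vanishes when the lines do not span $W$ and satisfies
$$\sum_{i=0}^n(-1)^i\phi[\lambda_0,\ldots,\hat\lambda_i,\ldots,\lambda_n]=0.$$
Given a lattice in $W$, a modular symbol is determined by its values on the
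$n$-tuples of lines spanned by bases of this lattice [A-R]. So the complex valued
symbols invariant under a given congruence subgroup form a finite dimensional
space, and the $B$-valued ones form its tensor product with $B$. The group
$GL_3(\Q)$ acts on symbols on $\Q^3$ by
$(h\phi)[\lambda_1,\lambda_2,\lambda_3]=\phi[\lambda_1h,\lambda_2h,\lambda_3h]$.

Suppose that $n=2$. The lines are the cusps of the upper half plane, and the
$\Gamma_2(N)$-invariant symbols form the first cohomology of $X(N)(\C)$ relative
to its cusps. So each of them is uniquely a sum $\phi=\phi^c+\phi^b$ as follows.
The cuspidal part $\phi^c[\lambda,\mu]$ is the integral from $\lambda$ to $\mu$ of
a $B$-valued harmonic 1-form on $X(N)(\C)$. The other part is
$\phi^b[\lambda,\mu]=\kappa(\mu)-\kappa(\lambda)$ for a $\Gamma_2(N)$-invariant
function $\kappa$. The projection $\phi\mapsto\phi^c$ on smooth symbols does not
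depend on $N$, and commutes with isomorphisms of $W$ and with linear maps of $B$.

Now take $W=\Q^3$. A line family $\psi$ consists of a modular symbol
$\psi_\lambda$ on $\Q^3/\lambda$ for each line $\lambda$. A plane family $\chi$
consists of a modular symbol $\chi_P$ on each plane $P$. For three lines that span
$\Q^3$ we put
$$\eqalign{
\d\psi[\lambda_1,\lambda_2,\lambda_3]
&=\sum_\cyc\psi_{\lambda_1}[\lambda_2,\lambda_3],\cr
\d\chi[\lambda_1,\lambda_2,\lambda_3]
&=\sum_\cyc\chi_{\lambda_1+\lambda_2}[\lambda_1,\lambda_2].\cr}$$

The Tits building $\cal T$ is the connected graph whose vertices are the lines
and planes and whose edges are the flags. By [L-Sz, section 3] (see also [A-R])
the modular symbols on $\Q^3$ are the same as the elements of $H^1({\cal T},B)$,
where a cohomology class is evaluated on the hexagon formed by three lines and
the three planes they span. In other words they are the functions $\omega$ on
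flags, modulo those of the form $u(\lambda)-v(P)$. Any function $\omega$ on flags
gives two families
$$\psi_\lambda[P/\lambda,P'/\lambda]=\omega(\lambda,P')-\omega(\lambda,P),\qquad
\chi_P[\lambda,\mu]=\omega(\mu,P)-\omega(\lambda,P),$$
and $\d\psi=\d\chi$ is the symbol represented by $\omega$. Every family of either
kind comes from some $\omega$, so $\d$ always takes families to modular symbols.

We say that $\phi$ is a line symbol if $\phi=\d\psi$ for a {\it smooth} line
family $\psi$. The symbols $\psi_\lambda$ are then smooth, and their cuspidal
parts form a smooth line family $\psi^c$.

\proclaim Lemma 4.1. If $\psi$ is a smooth line family with $\d\psi=0$, then
$\psi^c=0$.

Proof. A function $\omega$ giving $\psi$ has the form $u(\lambda)-v(P)$, so
$\psi_\lambda[P/\lambda,P'/\lambda]=v(P)-v(P')$. Suppose that $\psi$ is invariant
under $\Gamma_3(N)$. Any two planes have a line in common, so for
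$\gamma\in\Gamma_3(N)$ the difference $v(P\gamma)-v(P)$ does not depend on $P$. It
is therefore a homomorphism from $\Gamma_3(N)$ to $B$, and is zero because
$\Gamma_3(N)$ has finite abelianization [Kaz]. So $v$ is invariant and
$\psi_\lambda=\psi_\lambda^b$, which is lemma 4.1.

We can therefore attach to each line symbol $\phi=\d\psi$ a well defined line
family $\phi^c=\psi^c$. The map $\phi\mapsto\phi^c$ is linear, and commutes with
$GL_3(\Q)$ and with linear maps of $B$.

For the rest of this section and in the next we take $B=\C$ and
$\Gamma=\Gamma_3(N)$. We let $M$ be the space of $\Gamma$-invariant modular
symbols on $\Q^3$. We let $M_{\rm line}$ be the subspace of symbols $\d\psi$ with
$\psi=\psi^c$ a $\Gamma$-invariant line family, and $M_{\rm plane}$ the subspace
of symbols $\d\chi$ with $\chi$ a $\Gamma$-invariant plane family. The exact
sequence of $GL_3(\Q)$-modules
$$0\rightarrow\C\rightarrow C^0({\cal T})\rightarrow C^1({\cal T})
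\rightarrow H^1({\cal T})\rightarrow0$$
gives a map $\delta$ from $M$ to $H^2(\Gamma,\C)$, by composing two connecting
homomorphisms.

\proclaim Lemma 4.2. The kernel of $\delta$ is contained in
$M_{\rm line}+M_{\rm plane}$.

Proof. Represent $\phi\in M$ by a function $\omega$ on flags. For each
$\gamma\in\Gamma$ we have
$$(\gamma\omega-\omega)(\lambda,P)=u_\gamma(\lambda)-v_\gamma(P)$$
for some functions $u_\gamma$ and $v_\gamma$. The condition $\delta\phi=0$ means
that we can choose these so that $\gamma\mapsto u_\gamma$ and
$\gamma\mapsto v_\gamma$ are 1-cocycles.

Then $\gamma\mapsto u_\gamma(\lambda)$ is a homomorphism on the stabilizer of
$\lambda$ in $\Gamma$. This stabilizer is the semidirect product of $\Gamma_2(N)$
and a unipotent radical $N\Z^2$. A subgroup of finite index in the radical lies in
the commutator subgroup, so the homomorphism vanishes on the radical. In the same
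way $\gamma\mapsto v_\gamma(P)$ vanishes on the unipotent radical of the
stabilizer of $P$. If $(\lambda,P)$ is a flag then the two homomorphisms agree on
its stabilizer, which is generated by the two radicals. So both vanish on this
stabilizer.

By Shapiro's lemma $u_\gamma$ therefore becomes a coboundary when we regard it as a
function on flags; say $u_\gamma=\gamma\omega_1-\omega_1$. The line family $\psi$
of $\omega_1$ is $\Gamma$-invariant, and so is the plane family of
$\omega-\omega_1$. Hence $\phi-\d\psi\in M_{\rm plane}$.

Finally, choosing invariant functions $\kappa$ for the symbols $\psi_\lambda^b$ on
one line in each $\Gamma$-orbit shows that $\psi-\psi^c$ comes from a
$\Gamma$-invariant function on flags. So $\d(\psi-\psi^c)$ is also in
$M_{\rm plane}$, and lemma 4.2 is proved.

\proclaim 5.~Hecke eigenvalues of modular symbols.

In this section we find the possible sizes of Hecke eigenvalues on
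$M/M_{\rm line}$.

Fix a prime $p\equiv1\bmod N$. For $j=1,2$ let $\Delta_j$ be the set of integer
matrices $h\equiv1\bmod N$ with $\det h=p^j$ and $ph^{-1}$ integral. The cosets
$h\Gamma$ in $\Delta_j$ correspond to the subspaces of codimension $j$ in $\F_p^3$,
by taking the column space of $h$ mod $p$. We put
$$T_j\phi=\sum_{h\in\Delta_j/\Gamma}h\phi.$$
These operators act in the same way on $\Gamma$-invariant families, and they
preserve $M_{\rm line}$ and $M_{\rm plane}$. They also act on the cohomology of
$\Gamma$ with coefficients in any $GL_3(\Q)$-module, compatibly with connecting
homomorphisms, so they commute with $\delta$.

\proclaim Theorem 5.1. Suppose that $T_1$ and $T_2$ act as scalars $t_1$ and $t_2$
on a nonzero subquotient of $M/M_{\rm line}$. Then either
$|t_1|\ge p^2-2\sqrt p$ or $|t_1|=|t_2|$.

Proof. By lemma 4.2 and the Jordan--H\"older theorem, the pair $(t_1,t_2)$ occurs
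in a subquotient either of the space of $\Gamma$-invariant plane families or of
$\delta(M)$.

We first look at plane families. These form a finite sum, over the $\Gamma$-orbits
of planes $P$, of copies of the space of $\Gamma_2(N)$-invariant symbols in
dimension 2. As $SL_3(\Z)$ normalizes $\Gamma$ and $\Delta_1$, it is enough to
calculate $(T_1\chi)_P$ when $P$ is spanned by $e_1$ and $e_2$. As representatives
of $\Delta_1/\Gamma$ we can take the block matrices
$$\pmatrix{1&0\cr v&p\cr}\qquad\hbox{and}\qquad\pmatrix{k&0\cr0&1\cr}.$$
Here $v$ runs through $N\Z^2$ mod $p$, and $k$ through $p+1$ matrices of
determinant $p$, congruent to 1 mod $N$, with distinct column spaces mod $p$. All
of these preserve $P$, and we get
$$(T_1\chi)_P[\lambda,\mu]=p^2\chi_P[\lambda,\mu]+\sum_k\chi_P[\lambda k,\mu k].$$
The last sum is the usual Hecke operator on modular symbols. On the symbols
$\phi^b$ it is multiplication by $p+1$, because $\lambda k$ is
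$\Gamma_2(N)$-equivalent to $\lambda$. On cuspidal symbols its eigenvalues have
absolute value at most $2\sqrt p$. So in this case $|t_1|\ge p^2-2\sqrt p$.

Now we look at $\delta(M)$. Let $V$ be the oriented 5-manifold
$\Gamma\backslash SL_3(\R)/SO_3(\R)$, so that $H^2(\Gamma,\C)=H^2(V,\C)$. Up to
sign $\delta$ is a differential in the spectral sequence for the
$\Gamma$-equivariant cohomology of $\cal T$, so $\delta(M)$ maps to zero in
$H^2_\Gamma({\cal T},\C)$. By [B-S, section 8] this last group is the cohomology of
the boundary of the Borel--Serre compactification of $V$. Hence every class in
$\delta(M)$ is represented by a closed 2-form on $V$ of compact support.

Let $L$ be the Hilbert space of square integrable 2-forms on $V$, modulo the
closure of the differentials of 1-forms of compact support. Let $L_0$ be the image
in $L$ of the closed 2-forms of compact support. This is a quotient of
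$H^2_c(V,\C)$, so it has finite dimension. A closed 2-form of compact support with
zero image in $L$ has zero pairing with every closed 3-form of compact support, and
so is exact by Poincar\'e duality. Therefore $\delta(M)$ is a subquotient of $L_0$,
compatibly with $T_1$ and $T_2$.

The map $h\mapsto ph^{-1}$ exchanges $\Delta_1$ and $\Delta_2$, and scalars act
trivially on the symmetric space, so $T_1$ and $T_2$ are adjoint on $L_0$. It
follows that every subquotient of $L_0$ is isomorphic to an invariant subspace, and
that $t_2=\bar t_1$. This finishes the proof of theorem 5.1.

\proclaim 6.~The modular symbol $\Phi$.

In this section we turn products of Siegel units into modular symbols, as in
[B-P-P-S], while keeping track of the terms $f(0)u_k$ of lemma 2.1.

Let $W$ be a rational vector space of dimension $n=2$ or 3 with a given lattice, and
let $f$ be a test function on $\Hom(W,\Q^2)$. A basis $v_1,\ldots,v_n$ of $W$
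identifies $\Hom(W,\Q^2)$ with $(\Q^2)^n$, and hence identifies test functions with
sums of tensors $f_1\otimes\cdots\otimes f_n$. We define
$\langle v_1,\ldots,v_n;f\rangle\in A^n$ by linearity and
$$\langle v_1,\ldots,v_n;f_1\otimes\cdots\otimes f_n\rangle=g(f_1)\cdots g(f_n).$$
This is alternating in the $v_i$, and is not affected by changing their signs. If
the lines $\lambda_i$ span $W$ we put
$$\Phi_f[\lambda_1,\ldots,\lambda_n]=\langle v_1,\ldots,v_n;f\rangle,$$
where $v_i$ is a primitive lattice vector in $\lambda_i$. Otherwise we put it equal
to 0.

We write $f_\lambda$ for the restriction of $f$ to $\Hom(W/\lambda,\Q^2)$, and give
$W/\lambda$ the image of the lattice of $W$. We say that $\lambda$ {\it meets} $f$ if
$f_\lambda\ne0$. When $W=\Q^3$ we use the lattice $\Z^3$ and identify
$\Hom(W,\Q^2)$ with the space of $3\times2$ matrices $y$, so that $f_\lambda$ is the
restriction of $f$ to the matrices with $\lambda y=0$.

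\proclaim Lemma 6.1. The function $\Phi_f$ is a modular symbol. Suppose that $n=3$
and that in its definition we multiply the primitive vector of each line $\lambda$ by
some $r(\lambda)\in\Q^*$. Then $\Phi_f$ changes to $\Phi_f+\d\psi$, where
$\psi_\lambda=u_{r(\lambda)}\Phi_{f_\lambda}$.

Proof. We treat $n=2$ before $n=3$, and begin with the effect of rescaling. By lemma
2.1, replacing $v_i$ by $rv_i$ adds the constant $f_i(0)u_r$ to the $i$th factor.
Terms containing two constants vanish.

For $n=2$ the total change is therefore $\kappa(\lambda_1)-\kappa(\lambda_2)$, where
$\kappa(\lambda)=u_{r(\lambda)}g(f_\lambda)$. Here $g(f_\lambda)$ depends on a choice
of basis of $W/\lambda$, but only up to constants, so $\kappa$ is well defined. For
$n=3$ the change is
$$\sum_\cyc u_{r(\lambda_1)}\langle v_2,v_3;f_{\lambda_1}\rangle.$$
The images of $v_2$ and $v_3$ in $W/\lambda_1$ need not be primitive, but making them
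primitive only adds terms with two constants. So this sum is
$\d\psi[\lambda_1,\lambda_2,\lambda_3]$. In both cases the change is a modular symbol.

It remains to check the relation for $n+1$ lines. We can assume that they are
distinct and span $W$, as otherwise the relation is trivial. By what we have just
shown, we may use any nonzero vectors in them.

For $n=2$ we choose vectors $v_1$, $v_2$, $v_1+v_2$, and need
$$\langle v_1,v_2;f\rangle
=\langle v_1+v_2,v_2;f\rangle+\langle v_1,v_1+v_2;f\rangle.$$
In the coordinates given by $v_1$ and $v_2$, the test functions are spanned by the
sets $m(a+\Z^2)\times m(b+\Z^2)$. For these the identity is lemma 2.2 with $g_0=u_m$.

For $n=3$ the same identity holds with a fixed third vector inserted, and this deals
with the case when three of the four lines lie in a plane. Otherwise we choose vectors
with $v_0=v_1+v_2+v_3$ and put $w=v_1+v_2$. Leaving out $f$, four applications of the
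identity give
$$\eqalign{\langle v_1,v_2,v_3\rangle
&=\langle w,v_2,v_3\rangle+\langle v_1,w,v_3\rangle\cr
&=\langle v_0,v_2,v_3\rangle+\langle w,v_2,v_0\rangle
+\langle v_1,v_0,v_3\rangle+\langle v_1,w,v_0\rangle\cr
&=\langle v_0,v_2,v_3\rangle+\langle v_1,v_0,v_3\rangle
+\langle v_1,v_2,v_0\rangle.\cr}$$
This is the required relation, so lemma 6.1 is proved.

From now on $W=\Q^3$. We have $\gamma\Phi_f=\Phi_{\gamma f}$ for
$\gamma\in GL_3(\Z)$, so $\Phi_f$ is smooth. For rational matrices there are
correction terms, and the important point is where they are supported.

\proclaim Lemma 6.2. Let $h\in GL_3(\Q)$ and $k\in GL_2^+(\Q)$.
\item{1.} $h\Phi_f-\Phi_{hf}=\d\psi$ for a smooth line family $\psi$ supported on the
lines that meet $hf$.
\item{2.} $\Phi_{fk}-\Phi_f|k=\d\psi$ for a smooth line family $\psi$ supported on the
lines that meet $f$.

Proof. We have $\langle v_1h,v_2h,v_3h;f\rangle=\langle v_1,v_2,v_3;hf\rangle$. So
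$h\Phi_f$ is obtained from $hf$ in the same way as $\Phi_{hf}$, except that it uses the
primitive vectors of $\Z^3h^{-1}$ in place of those of $\Z^3$. By lemma 6.1 the
difference is $\d\psi$ with $\psi_\lambda=u_{r(\lambda)}\Phi_{(hf)_\lambda}$, where
$r(\lambda)$ is the ratio of the two primitive vectors. This family vanishes unless
$\lambda$ meets $hf$, and it is invariant under any congruence subgroup that fixes $hf$
and both lattices.

For part 2 we take $\psi_\lambda=u_k\cdot(\Phi_{f_\lambda}|k)$, which is smooth and has
the stated support. Both sides are modular symbols, so it is enough to compare their
values on a basis of $\Z^3$. In that case the identity comes from expanding
$$\prod_{i=1}^3\big(g(f_i)|k+f_i(0)u_k\big)$$
and using $u_ku_k=0$. Lemma 6.2 follows.

\proclaim 7.~Reduction to boundary terms.

In this section we use a prime $p\equiv1\bmod N$ to show that $\Phi_f$ is a line symbol,
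and that the products $g_ag_bg_c$ only depend on its cuspidal part.

\proclaim Theorem 7.1. Let $x$ be a rational $3\times2$ matrix and let
$f=x+\Z^{3\times2}$. Then $\Phi_f=\d\psi+\d\psi'$ for smooth line families $\psi$ and
$\psi'$ such that $\psi=\psi^c$ and $\psi'$ is supported on the lines that meet $f$.

Proof. Choose $N$ with $Nx$ integral and a prime $p\ge7$ with $p\equiv1\bmod N$, and use
the notation of section 5. The symbol $\Phi_f$ is invariant under $\Gamma$. Its values on
bases of $\Z^3$ are zero or products of Siegel units of level $N$, so it lies in
$M\otimes A^{\Gamma_2(N)}$.

The matrices $y\in x+\Z^{3\times2}$ can be reduced mod $p$. For $h\in\Delta_j$, the set
$hf$ consists of those $y\in x+\Z^{3\times2}$ whose column space mod $p$ lies in that of
$h$. Similarly, if the $k_i$ are the matrices defining $T$, then $fk_i$ consists of those
$y$ whose row space mod $p$ lies in that of $k_i$. We write $f'$ for the image of $f$
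under the scalar matrix $p$, which consists of those $y$ that vanish mod $p$. According
as $y$ has rank 0, 1, or 2 mod $p$, we find the following values at $y$.
$$\matrix{
&\hbox{rank 0}&\hbox{rank 1}&\hbox{rank 2}\cr
\sum_{h\in\Delta_1/\Gamma}hf&p^2+p+1&p+1&1\cr
\sum_{h\in\Delta_2/\Gamma}hf&p^2+p+1&1&0\cr
\sum_ifk_i&p+1&1&0\cr
f'&1&0&0\cr}$$
Hence
$$\sum_{h\in\Delta_1/\Gamma}\Phi_{hf}=\Phi_f+p\sum_i\Phi_{fk_i},\qquad
\sum_{h\in\Delta_2/\Gamma}\Phi_{hf}=p^2\Phi_{f'}+\sum_i\Phi_{fk_i}.$$

Let $M_f\subset M$ be the space of symbols $\d\psi'$ with $\psi'$ a $\Gamma$-invariant
line family supported on the lines that meet $f$. All the sets $hf$ and $f'$ are
contained in $f$, so any line that meets one of them also meets $f$. In particular, if
$h\in\Delta_j$ and $\lambda h$ meets $f$, then $\lambda$ meets $hf$ and therefore meets
$f$. So $M_f$ is stable under $T_1$ and $T_2$.

By lemma 6.2 and the identities above, each of
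$$T_1\Phi_f-\Phi_f|(1+pT),\qquad T_2\Phi_f-\Phi_f|(p^2+T)$$
is $\d$ of a smooth line family supported on the lines that meet $f$. These two symbols
are $\Gamma$-invariant, and so is the set of lines that meet $f$. By averaging the
families over $\Gamma$ we see that both symbols lie in $M_f\otimes A$.

Put $Q=M/(M_{\rm line}+M_f)$ and let $\bar\Phi$ be the image of $\Phi_f$ in
$Q\otimes A^{\Gamma_2(N)}$. We have shown that
$$T_1\bar\Phi=\bar\Phi|(1+pT),\qquad T_2\bar\Phi=\bar\Phi|(p^2+T),$$
and the theorem will follow if $\bar\Phi=0$.

Suppose not, and let $B$ be the smallest subspace of $A^{\Gamma_2(N)}$ with
$\bar\Phi\in Q\otimes B$. It is nonzero and finite dimensional, and the second equation
shows that it is stable under $T$. Choose an eigenvector of $T$ in the dual of $B$, with
eigenvalue $t$. Applying it to $\bar\Phi$ gives an element of $Q$, which is nonzero by the
minimality of $B$, and on which $T_1$ and $T_2$ act as $t_1=1+pt$ and $t_2=p^2+t$. By
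corollary 3.2 we have $|t|\le2\sqrt p$. As $p\ge7$ it follows that
$$|t_1|\le1+2p\sqrt p<p^2-2\sqrt p\le|t_2|.$$
This contradicts theorem 5.1, so theorem 7.1 is proved.

Every test function is a combination of images under scalar matrices of the sets in
theorem 7.1. So by lemma 6.2 the symbol $\Phi_f$ is a line symbol for every $f$, and by
lemma 4.1 we can define a linear map $\Psi$ from test functions to $A$ by
$$\Psi(f)=(\Phi_f^c)_{e_3}[e_1,e_2].$$
We write $\Psi(a,b,c)$ for $\Psi(x+\Z^{3\times2})$ when $x$ has rows $a$, $b$, $c$.

\proclaim Corollary 7.2. If $a$, $b$, $c$ are all nonzero then
$$g_ag_bg_c=\Psi(a,b,c)+\Psi(b,c,a)+\Psi(c,a,b).$$

Proof. Take $f$ as in theorem 7.1. The left hand side is $\Phi_f[e_1,e_2,e_3]$. None of
the lines $e_i$ meets $f$, so $\psi'_{e_i}=0$ and $(\Phi_f^c)_{e_i}=\psi_{e_i}$. Hence
$$\Phi_f[e_1,e_2,e_3]=\sum_\cyc(\Phi_f^c)_{e_3}[e_1,e_2].$$
Permuting the rows cyclically turns this into corollary 7.2.

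\proclaim Corollary 7.3. Suppose that $f$ vanishes on all matrices whose third row is zero.
\item{1.} $\Psi(hf)=\Psi(f)$ if $h$ multiplies the three rows by nonzero rational numbers,
or adds multiples of the third row to the other two.
\item{2.} $\Psi(fk)=\Psi(f)|k$ for all $k\in GL_2^+(\Q)$.

Proof. The line $e_3$ meets neither $f$ nor $hf$, so the correction terms in lemma 6.2
vanish at $e_3$. The matrices $h$ fix the line $e_3$ and the two lines $e_1$, $e_2$ of
$\Q^3/e_3$. Corollary 7.3 now follows because $\phi\mapsto\phi^c$ commutes with $h$ and
with the action of $k$ on $A$.

\proclaim 8.~The vanishing theorem.

In this section we use a prime dividing the level to show that the boundary terms are zero.

\proclaim Lemma 8.1. If $c\ne0$ then $\Psi(a,b,c)=0$.

Proof. Choose a prime $\ell$ dividing the order of $c$. We write $a=a'+a''$, where the order
of $a'$ is a power of $\ell$ and that of $a''$ is prime to $\ell$, and similarly for $b$ and
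$c$. Let $n$ be a positive integer prime to $\ell$ that kills $a''$, $b''$, $c''$, and let
$d>2$ be a power of $\ell$ with $d\equiv1\bmod n$.

We make three reductions, each using corollary 7.3. Firstly, splitting $c+\Z^2$ into cosets
of $\ell^e\Z^2$ and rescaling the third row gives
$$\Psi(a,b,c)=\sum_{\ell^ec_1=c}\Psi(a,b,c_1).$$
For each $c_1$ in this sum we have $nc_1''=0$, and the order of $c_1'$ is $\ell^e$ times that
of $c'$. By taking $e$ large we may therefore assume that the order $m$ of $c'$ is divisible
by $d$ and kills $a'$ and $b'$. Secondly, by acting with $SL_2(\Z)$ we may assume that
$c'=(0,1/m)$. Thirdly, $c'$ is an integer multiple of $c$, so $\Psi(a,b,c)$ does not change
if we add integer multiples of $c'$ to $a$ or $b$. So we may assume that the second
coordinates of $a'$ and $b'$ are zero.

The element $w=\Psi(a,b,c)$ is fixed by $\Gamma_2(mn)$. We put
$$k_j=\pmatrix{d&0\cr0&1\cr}\pmatrix{1&0\cr jmn&1\cr}=\pmatrix{d&0\cr jmn&1\cr},
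\qquad0\le j<d.$$
An element $\gamma$ of $\Gamma_2(mn)$ satisfies $k_0\gamma k_0^{-1}\in\Gamma_2(mn)$ exactly
when its lower left entry is divisible by $dmn$. As $d$ divides $m$, it follows that the $d$
cosets $\Gamma_2(mn)k_j$ make up the double coset of $k_0$. So they define a Hecke operator
$Z$ of level $mn$.

We calculate $w|Z$ by finding the effect of $k_j$ on each row. As $d$ divides $m$ we have
$\Z^2k_j=d\Z\times\Z$. Represent $a$ by $(\alpha+s/n,t/n)$ with $m\alpha$, $s$, $t$ integers.
Then
$$d^{-1}ak_j=a+\Big({jmt\over d},{(1-d)t\over nd}\Big)\in a+(\Z\times d^{-1}\Z).$$
Hence
$$d^{-1}(a+\Z^2)k_j=\bigcup_{0\le i<d}\big(a+(0,i/d)+\Z^2\big).$$
This is a disjoint union and does not depend on $j$. The same holds for $b$. Next represent
$c$ by $(s/n,1/m+t/n)$ for some integers $s$, $t$. Then
$$ck_j=c+\big(jn+jmt+(d-1)s/n,\,0\big).$$
The first coordinate of the last term is an integer, and it runs through all classes mod $d$
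as $j$ does. So the $d$ sets $(c+\Z^2)k_j$ form a partition of $c+\Z^2$.

We now apply part 2 of corollary 7.3 to each $k_j$, sum over $j$, and use part 1 to divide
the first two rows by $d$. This gives
$$w|Z=\sum_{0\le i,i'<d}\Psi\big(a+(0,i/d),\,b+(0,i'/d),\,c\big).$$
The points $(0,i/d)$ are integer multiples of $c'$, so each of the $d^2$ terms is equal to
$w$. Thus $w|Z=d^2w$. By corollary 3.2 the eigenvalues of $Z$ have absolute value at most
$d$, so $w=0$ and lemma 8.1 is proved.

\proclaim Theorem 8.2. For all $N\ge3$ and all nonzero $a,b,c\in(N^{-1}\Z/\Z)^2$, the product
$g_ag_bg_c$ is zero in $H^3(Y(N),\Q(3))$. In particular the Milnor symbol of any three Siegel
units is torsion.

Proof. By corollary 7.2 and lemma 8.1 the product vanishes in $A$, and $H^3(Y(N),\Q(3))$
injects into $A$. Restricting to the generic point gives the rest of theorem 8.2.

\proclaim 9.~Consequences and examples.

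In this section we restate theorem 8.2 in some forms that do not mention Siegel units. We use
freely the fact that rational motivic cohomology injects under algebraic extensions of the
ground field and under finite coverings of smooth curves. We also use the theorem of Kubert
and Lang [K-L, chapter 2] that, after tensoring with $\Q$, the units of $Y(N)$ are spanned by
the constants and the Siegel units of level $N$.

\proclaim Corollary 9.1. Let $Y$ be the affine modular curve over $\Q$ of a subgroup $G$ of
$GL_2(\Z/N\Z)$ with surjective determinant, such as $Y_0(N)$ or $Y_1(N)$. Then the product of
any $n\ge3$ units of $Y$ is zero in $H^n(Y,\Q(n))$, and their symbol is a torsion element of
$K_n^M(\Q(Y))$.

Proof. Up to torsion, the group $GL_2(\Z/N\Z)$ permutes the Siegel units of level $N$, and it
acts on the field of constants $\Q(e^{2\pi i/N})$ through the determinant [Ka, section 1].
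Write a unit of $Y$ as a rational combination of Siegel units and elements of this field, and
average over $G$. The constants then become elements of $\Q^*\otimes\Q$, which lie in the span
of the Siegel units. So every unit of $Y$ is in this span, and corollary 9.1 follows from
theorem 8.2.

By a Beilinson element we mean a class in $H^2(X(N),\Q(2))$ whose restriction to $Y(N)$ is a
combination of products of two units, or the image of such a class under a nonconstant map from
$X(N)$ to a smooth projective curve. These are the classes used in [Be85].

\proclaim Corollary 9.2. If $\xi$ is a Beilinson element on a curve $C$ and $r\in\Q^*$, then
the cup product $\xi\cdot r$ is zero in $H^3(C,\Q(3))$.

Proof. By the projection formula we may take $C=X(N)$. Expand the restriction of $\xi\cdot r$
to $Y(N)$ in terms of constants and Siegel units. The terms with two constants vanish. The
others vanish by theorem 8.2, because $r$ is in the span of the Siegel units. So $\xi\cdot r$
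is pushed forward from classes $\kappa_s\in H^1(\Qbar,\Q(2))$ at the cusps $s$, and equals
$\sum_s[s]\cdot\pi^*\kappa_s$, where $\pi$ is the map to a point.

All cusps have the same class in ${\rm Pic}(X(N))\otimes\Q$ by the Manin--Drinfeld theorem [D],
so this is $[\infty]\cdot\pi^*\sum_s\kappa_s$. Finally $\sum_s\kappa_s=\pi_*\xi\cdot r$, and
$\pi_*\xi$ lies in $H^0(\Qbar,\Q(1))=0$. Corollary 9.2 follows.

{\bf Example 9.3.} The curve $X_1(11)$ is $y^2+y=x^3-x^2$, and the divisors of $x$ and $y$ are
supported on its five rational points, which are cusps. So $\{x,y,r\}$ is a torsion element of
$K_3^M$ of its function field for every $r\in\Q^*$.

{\bf Example 9.4.} Let $E$ be an elliptic curve in Weierstrass form over any field $F$ of
characteristic 0. Consider the nonzero quotients
$${x(P_1)-x(P_2)\over x(P_3)-x(P_4)},$$
where the $P_i$ are nonzero torsion points in $E(F)$ and the denominator is nonzero. Then the
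symbol of any three such quotients is torsion in $K_3^M(F)$. To see this we may take $F$
algebraically closed, so that $E$ with a suitable level structure is a point of $Y(N)$. The
formula
$$\wp(z)-\wp(w)=-{\sigma(z+w)\sigma(z-w)\over\sigma(z)^2\sigma(w)^2}$$
shows that, up to roots of unity, the quotients are the values at this point of products of
powers of Siegel units. So we can pull back theorem 8.2.

\proclaim 10.~Open problems.

{\bf Problem 10.1.} Is $g_ag_b\cdot r=0$ for every $r\in\Qbar^*$? This would extend corollary 9.1
to all units of modular curves over all number fields. Our proof only reaches the constants that
lie in the span of the Siegel units, and does not cover cyclotomic units.

{\bf Problem 10.2.} Is there an analogue of theorem 8.2 for products of three Eisenstein symbols
of higher weight? The main thing missing is a replacement for lemma 3.1, since the Hecke action
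on the motive of a Kuga--Sato variety is not known to be determined by its action on cohomology.

{\bf Problem 10.3.} What are the orders of the triple products in integral motivic cohomology?
The proof suggests that they are controlled by congruences between interior and boundary classes
for $SL_3$, much as Sharifi's conjectures [S] relate symbols of cyclotomic units to Eisenstein
congruences for $SL_2$.

\proclaim References.

\item{[A-R]} A. Ash, L. Rudolph, The modular symbol and continued fractions in higher dimensions,
Invent. Math. 55 (1979), 241--250.
\item{[B-T]} H. Bass, J. Tate, The Milnor ring of a global field, in ``Algebraic $K$-theory II'',
Lecture Notes in Math. 342, Springer 1973, 349--446.
\item{[Be85]} A. A. Beilinson, Higher regulators and values of $L$-functions, J. Soviet Math. 30
(1985), 2036--2070.
\item{[Be87]} A. A. Beilinson, Height pairing between algebraic cycles, in ``$K$-theory,
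arithmetic and geometry'', Lecture Notes in Math. 1289, Springer 1987, 1--26.
\item{[B-C-G]} N. Bergeron, P. Charollois, L. E. Garc\'\i a, ``Cocycles de groupe pour $GL_n$ et
arrangements d'hyperplans'', CRM Monograph Series, A.M.S. 2023.
\item{[Bl]} S. Bloch, Algebraic cycles and higher $K$-theory, Adv. Math. 61 (1986), 267--304. The
moving lemma for higher Chow groups, J. Algebraic Geom. 3 (1994), 537--568.
\item{[B-S]} A. Borel, J.-P. Serre, Corners and arithmetic groups, Comment. Math. Helv. 48 (1973),
436--491.
\item{[Br08]} F. Brunault, Beilinson--Kato elements in $K_2$ of modular curves, Acta Arith. 134
(2008), 283--298.
\item{[Br20]} F. Brunault, On the $K_4$ group of modular curves, arXiv:2009.07614.
\item{[Bu]} C. Busuioc, The Steinberg symbol and special values of $L$-functions, Trans. A.M.S.
360 (2008), 5999--6015.
\item{[B-P-P-S]} C. Busuioc, J. Park, O. Patashnick, G. Stevens, Modular symbols with values in
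Beilinson--Kato distributions, preprint 2023.
\item{[D]} V. G. Drinfeld, Two theorems on modular curves, Funct. Anal. Appl. 7 (1973), 155--156.
\item{[Ga]} H. Garland, A finiteness theorem for $K_2$ of a number field, Ann. of Math. 94 (1971),
534--548.
\item{[Go]} A. B. Goncharov, Euler complexes and geometry of modular varieties, Geom. Funct. Anal.
17 (2008), 1872--1914.
\item{[H]} R. Howe, $\theta$-series and invariant theory, Proc. Symp. Pure Math. 33, part 1,
A.M.S. 1979, 275--285.
\item{[Ka]} K. Kato, $p$-adic Hodge theory and values of zeta functions of modular forms,
Ast\'erisque 295 (2004), 117--290.
\item{[Kaz]} D. A. Kazhdan, Connection of the dual space of a group with the structure of its
closed subgroups, Funct. Anal. Appl. 1 (1967), 63--65.
\item{[K-L]} D. S. Kubert, S. Lang, ``Modular units'', Grundlehren der mathematischen
Wissenschaften 244, Springer 1981.
\item{[L-Sc]} R. Lee, J. Schwermer, Cohomology of arithmetic subgroups of $SL_3$ at infinity,
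J. Reine Angew. Math. 330 (1982), 100--131.
\item{[L-Sz]} R. Lee, R. H. Szczarba, On the homology and cohomology of congruence subgroups,
Invent. Math. 33 (1976), 15--53.
\item{[S]} R. Sharifi, A reciprocity map and the two-variable $p$-adic $L$-function, Ann. of Math.
173 (2011), 251--300.
\item{[S-V]} R. Sharifi, A. Venkatesh, Eisenstein cocycles in motivic cohomology, Compositio Math.
160 (2024).
\item{[Su]} A. A. Suslin, Reciprocity laws and the stable rank of polynomial rings, Izv. Akad. Nauk
SSSR Ser. Mat. 43 (1979), 1394--1429.
\bye
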